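\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cB}{\overline{\mathbb{B}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\db}{\overline\partial}
\newcommand{\tn}{\widetilde\nabla}
\newcommand{\La}{\langle}
\newcommand{\Ra}{\rangle}
\newcommand{\Mult}{\operatorname{Mult}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Similarity in the ball]{Curvature does not determine similarity to the backward shift in the ball}
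\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the disk, an $n$-hypercontraction is similar to a backward Bergman shift exactly when the traces of the two curvatures differ by the Laplacian of a bounded function. We show that this criterion fails in the ball of $\C^d$ for every $d\ge2$, every rank $m\ge2$ and every kernel $(1-\La z,w\Ra)^{-s}$ with $s>1$. For the same spaces, complemented submodules need not be free, and the corona theorem for multipliers fails. Thus the corona theorem of Costea, Sawyer and Wick stops exactly at the Drury--Arveson space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Notation}
\begin{itemize}
\item[$\B_d$] the unit ball of $\C^d$; we write $\D:=\B_1$ and $\B:=\B_2$;
\item[$\ell$, $\rho$] $\ell(z):=1-|z|^2$ and $\rho(z,w):=|1-\La z,w\Ra|$;
\item[$d\tau$] the invariant measure $\ell^{-3}dV$ on $\B$;
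\item[$R$] the radial derivative;
\item[$\tn$] the invariant gradient, $|\tn f|^2:=\ell\,(|\nabla f|^2-|Rf|^2)$;
\item[$\lesssim$, $\asymp$] one-sided and two-sided estimates up to constants.
\end{itemize}
A \emph{line} is an affine complex line $L\subset\C^2$ that meets $\B$, and $\p L:=L\cap\p\B$. For a finite family of lines, the product of their defining affine forms is called its \emph{defining polynomial}.

\setcounter{section}{-1}
\section{Introduction}

Cowen and Douglas \cite{CD} showed that an operator with a complete analytic family of eigenvectors is determined up to unitary equivalence by the curvature of its eigenvector bundle and the covariant derivatives of that curvature. Whether curvature can also detect similarity is a much harder question; see \cite[Question 4]{D}.

There is a complete answer when one of the two operators is a backward shift. Kwon and Treil \cite{KT} treated contractions and the Hardy space. Douglas, Kwon and Treil \cite{DKT} treated $n$-hypercontractions and weighted Bergman spaces. In any finite rank, similarity to the backward shift is equivalent to a bounded isomorphism of the eigenvector bundles. It is also equivalent to the existence of a bounded potential for the difference of the traces of the curvatures. The proofs use the analytic projections of Treil and Wick \cite{TW} and the inner--outer factorization.

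It is natural to ask for the same theorem for commuting tuples in the ball. Sufficient conditions under additional hypotheses are given in \cite{JJKX}. Each of the two tools above leads to a further question. Douglas, Foias and Sarkar \cite{DFS} asked whether complemented submodules of $\mathcal R\otimes\C^N$ are free for the standard Hilbert modules $\mathcal R$ over the ball; see \cite{BS} for the related notions of projective free and Hermite algebras. Costea, Sawyer and Wick \cite{CSW} proved the corona theorem for the multipliers of the space with kernel $(1-\La z,w\Ra)^{-s}$ when $s\le1$, and left the range $1<s\le d$ open.

We show that all three questions have a negative answer as soon as $s>1$ and $d\ge2$. The examples come from a single construction. Given a bounded simply connected domain $Y\subset\C^n$, we produce a map $\Phi$ from the ball to $\overline Y$ that is a multiplier for \emph{all} $s>1$, and such that every bounded holomorphic function has a holomorphic function of $\Phi$ among its cluster values. Topological and analytic obstructions on $Y$ then become obstructions in the ball.

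The construction places many copies of a given map along a tree of complex lines on which the map is constant. The maximum principle forces any bounded holomorphic function to be almost constant on the lines of some copy. The tree is so thin that the multiplier norms stay under control for every $s>1$. We repeat this for one value of the map at a time, following the pattern of the partite construction of Ne\v set\v ril and R\"odl in Ramsey theory \cite{NR}. The other ingredients are classical: Klein's combination of discrete groups, Poincar\'e series, peak sets, and the $Q_p$ seminorms of \cite{OYZ}. Earlier counterexamples to the corona theorem, such as those of Sibony \cite{Si} and L\'arusson \cite{L}, live on specially constructed domains and Riemann surfaces; the latter also come from discrete groups acting on the ball.

\section{Preliminaries}

For $s>0$, let $\M_s$ be the Hilbert space on $\B_d$ with reproducing kernel $k^s_w(z)=(1-\La z,w\Ra)^{-s}$. It is the Drury--Arveson space for $s=1$, a Besov--Sobolev space for $1<s<d$, the Hardy space for $s=d$, and a weighted Bergman space for $s>d$. We have $\Mult(\M_s)\subset\Mult(\M_t)$ contractively when $s\le t$, and $\Mult(\M_s)=H^\infty(\B_d)$ when $s\ge d$. The \emph{backward shift} $S^*_{s,E}$ is the tuple $(M_{z_1}^*,\dots,M_{z_d}^*)$ on $\M_s\otimes E$. Its joint eigenspace at $\la\in\B_d$ is $k^s_{\bar\la}\otimes E$.

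A commuting tuple $T$ is an \emph{$n$-hypercontraction} if $(\mathrm{id}-\Sigma_T)^j(I)\ge0$ for $1\le j\le n$, where $\Sigma_T(X)=\sum_iT_i^*XT_i$. Restrictions of $S^*_{n,E}$ to invariant subspaces are $n$-hypercontractions. Conversely, every $n$-hypercontraction whose eigenvectors over $\B_d$ span the space is unitarily equivalent to such a restriction \cite{MV}.

Suppose the joint eigenspaces of $T$ form a holomorphic bundle of rank $m$ over $\B_d$, and let $G$ be the Gram matrix of a local holomorphic frame. Then $\Theta_T:=\p\db\log\det G$ is minus the trace of the curvature. If $T$ is a restriction of $S^*_{s,E}$, its eigenspaces have the form $k^s_{\bar\la}\otimes\mathcal N(\la)$, and
\begin{equation}\label{curv}
\Theta_T-\Theta_{S^*_{s,\C^m}}=\p\db\log|f|^2
\end{equation}
for any holomorphic frame $f$ of the line bundle $\Lambda^m\mathcal N$.

The rest of this section takes place in $\B=\B_2$. We use the following facts from \cite{Ru}. The function $\rho^{1/2}$ satisfies the triangle inequality on $\cB$, and $|z-w|^2\le2\rho(z,w)$. The quantity $|\tn f|$ is invariant under automorphisms. For an automorphism $\gamma$, put $\ell_\gamma:=\ell(\gamma0)=\ell(\gamma^{-1}0)$. Then
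\begin{equation}\label{mob}
\rho(\gamma z,\gamma w)=\frac{\ell_\gamma\,\rho(z,w)}{\rho(z,\gamma^{-1}0)\rho(w,\gamma^{-1}0)},
\qquad
\ell(\gamma z)=\frac{\ell_\gamma\,\ell(z)}{\rho(z,\gamma^{-1}0)^2}.
\end{equation}
The group $SU(1,1)$ acts on $\B$ preserving the line $z_2=0$, and it leaves invariant the function
$$
D(z):=\frac{\ell(z)}{1-|z_1|^2}\ge\ell(z).
$$
For $\sigma>1$ and a holomorphic function $f$ on $\B$, possibly vector-valued, put
$$
\|f\|_\sigma^2:=\sup_{\psi\in\operatorname{Aut}\B}\int_\B|\tn f(z)|^2\ell(\psi z)^\sigma d\tau(z),
\qquad
[f]:=\sup_\B\big(|f|+\ell^{-1/2}|\tn f|\big).
$$
The seminorm $\|\cdot\|_\sigma$ is invariant under automorphisms. The norm $[\,\cdot\,]$ is submultiplicative, and it is finite for functions holomorphic near $\cB$.

\begin{lm}\label{norms}
Let $\sigma>1$.
\begin{enumerate}
\item If $2-\sigma<b\le1$, then $\sup_\psi\int D(z)^b\ell(\psi z)^\sigma d\tau<\infty$. In particular, $\|f\|_\sigma\lesssim[f]$.
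\item $\|f\|_\sigma\lesssim\|f\|_{\Mult(\M_1)}$.
\item If $f$ is bounded and $\|f\|_\sigma<\infty$, then $f(z_1,z_2)$ is a multiplier of $\M_s$ on $\B_d$ for all $s>\sigma$ and $d\ge2$.
\item If $0<r<1$ and $f_r(z):=f(rz)$, then $\|f_r\|_\sigma\le\|f\|_\sigma$.
\end{enumerate}
\end{lm}

\begin{proof}
(1) By the invariance of $D$, we may assume that $a=\psi^{-1}0$ has $a_1=0$. Where $|z_1|>1/2$ we have $\rho(z,a)\gtrsim1$. Integrating first in $z_2$ bounds this part by a multiple of $\int_\D(1-|z_1|^2)^{\sigma-2}dA$. Where $|z_1|\le1/2$ we have $D\asymp\ell$, and \cite[1.4.10]{Ru} gives
$$
\ell(a)^\sigma\int_\B\ell(z)^{b+\sigma-3}\rho(z,a)^{-2\sigma}dV\lesssim\ell(a)^b.
$$

(2) The monomials are orthogonal for the mean of $|\tn f|^2$ over the sphere of radius $r$. For $f=z^\alpha$ with $|\alpha|=j$, this mean equals
$$
\ell\,(1+j\ell)\,r^{2j-2}\frac{j\,\alpha!}{(j+1)!}\lesssim\ell\,\|z^\alpha\|^2_{\M_1},\qquad\ell=1-r^2.
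$$
Hence $\int|\tn f|^2\ell^\sigma d\tau\lesssim\|f\|^2_{\M_1}$. Apply this to $f\circ\psi$, which has the same multiplier norm as $f$.

(3) Let $d=2$. Since $\|g\|_{\M_s}^2\asymp|g(0)|^2+\int|Rg|^2\ell^{s+2}d\tau$ and $\ell|Rf|\le|\tn f|$, it suffices to show that $\M_s$ embeds in $L^2(\nu)$ for $d\nu=|\tn f|^2\ell^sd\tau$. The hypothesis gives $\int_{\rho(z,\cdot)\le t}\ell^{\sigma-s}d\nu\lesssim t^\sigma$. Summing over dyadic $t\ge\ell(z)/2$, we get
$$
\int\rho(z,w)^{-s}\ell(w)^{\sigma-s}d\nu(w)\lesssim\ell(z)^{\sigma-s}.
$$
By Schur's test, the reproducing kernel defines a bounded operator on $L^2(\nu)$, and this gives the embedding. For $d>2$, expansion in $z_3,\dots,z_d$ writes $\M_s$ as an orthogonal sum of copies of the spaces $\M_{s+j}$ on $\B$, $j\ge0$.

(4) The function $f_r$ is a Poisson average of the rotations $f(e^{i\theta}z)$.
\end{proof}

A \emph{local limit} of a sequence $(f_j)$ is a locally uniform limit of a subsequence of $(f_j\circ\psi_j)$, where the $\psi_j$ are automorphisms.

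\begin{lm}\label{loc}
Let $1<\sigma'<\sigma$, and let $(f_j)$ be uniformly bounded with $\sup_j\|f_j\|_{\sigma'}<\infty$. Then $\limsup_j\|f_j\|_\sigma$ is at most the supremum of $\|f\|_\sigma$ over the local limits $f$ of the sequence.
\end{lm}

\begin{proof}
In the integral $\int|\tn(f_j\circ\psi_j)|^2\ell^\sigma d\tau$, the region $\ell<t$ contributes at most $t^{\sigma-\sigma'}\|f_j\|_{\sigma'}^2$. On the region $\ell\ge t$, use normal families.
\end{proof}

\begin{lm}\label{ext}
Let $L_1,\dots,L_r$ be lines that are pairwise disjoint in $\cB$. Let $e$ be holomorphic on the disks $L_j\cap\B$, with $|e|+\ell^{-1/2}|\tn e|\le1$, the gradient being taken along the disks. Then $e$ extends to a function $u$ on $\B$ with $[u]\le C(L_1,\dots,L_r)$.
\end{lm}

\begin{proof}
For the line $z_2=0$, take $u=e(z_1)$. Then $|\tn u|^2=\ell\,(1-|z_1|^2)|e'|^2\le\ell$. An automorphism carries this to any single line. In general, let $\pi_j$ be the defining polynomial of the lines other than $L_j$. Extend $e/\pi_j$ from $L_j$ to a function $u_j$, and put $u=\sum\pi_ju_j$.
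\end{proof}

\section{Main results}

Let $P$ be an $N\times N$ idempotent matrix with entries in $\Mult(\M_s)$. We denote by $T_{s,P}$ the restriction of $S^*_{s,\C^N}$ to the closed span of the spaces $k^s_{\bar\la}\otimes\ran P(\la)$. This span is the range of the idempotent $M_{P^\#}^*$, where $P^\#(z):=P(\bar z)^*$, and this idempotent commutes with the backward shift. So $T_{s,P}$ is a Cowen--Douglas tuple with eigenspaces $k^s_{\bar\la}\otimes\ran P(\la)$. It is an $n$-hypercontraction when $s=n$ is an integer.

\begin{thm}\label{main}
Let $d\ge2$ and $m\ge2$. There are idempotent matrix functions $P_1,P_2,\dots$ of rank $m$ on $\B_d$, whose entries are multipliers of $\M_s$ for all $s>1$, with the following properties. For $s>1$, put $T_0=S^*_{s,\C^m}$ and $T_k=T_{s,P_k}$.
\begin{enumerate}
\item For each $k$, there is a bounded plurisubharmonic function $\varphi_k$ on $\B_d$ with
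$$\p\db\varphi_k=\Theta_{T_k}-\Theta_{T_0}.$$
\item For $k\ne l$, there is no holomorphic isomorphism between the eigenvector bundles of $T_k$ and $T_l$ that is bounded and has a bounded inverse.
\end{enumerate}
In particular, no two of the tuples $T_0,T_1,T_2,\dots$ are similar.
\end{thm}

Theorem \ref{main} is a consequence of the next result, which takes up most of the paper.

\begin{thm}\label{transfer}
Let $d\ge2$, and let $Y\subset\C^n$ be a bounded simply connected domain. There is a holomorphic map $\Phi:\B_d\to\overline Y$ such that:
\begin{enumerate}
\item $F\circ\Phi\in\Mult(\M_s)$ for all $s>1$ and all $F$ holomorphic near $\overline Y$;
\item for every bounded holomorphic $g:\B_d\to\C^k$, there is a holomorphic $\widehat g:Y\to\C^k$ whose graph lies in the closure of $\{(\Phi(z),g(z)):z\in\B_d\}$.
\end{enumerate}
\end{thm}

\begin{cor}\label{serre}
Let $d\ge2$. There is a row $(f_1,f_2,f_3)$ that is right invertible over $\bigcap_{s>1}\Mult(\M_s)$ and is not a row of any invertible $3\times3$ matrix over $H^\infty(\B_d)$. Hence, for $s>1$, the algebra $\Mult(\M_s)$ is neither Hermite nor projective free. Moreover, $\M_s\otimes\C^3$ has a complemented submodule that is not similar to $\M_s\otimes E$ for any $E$.
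\end{cor}

\begin{cor}\label{corona}
Let $d\ge2$. There are $f_1,f_2\in\bigcap_{s>1}\Mult(\M_s)$ with $|f_1|+|f_2|\ge1/2$ for which the equation $f_1g_1+f_2g_2=1$ has no bounded holomorphic solution. Consequently, for $s>0$, the corona theorem holds for $\Mult(\M_s)$ if and only if $s\le1$.
\end{cor}

\begin{rem}
For $d=1$, statement (1) of Theorem \ref{main} is the Poisson equation of \cite{KT,DKT}, which is equivalent to similarity. So both $d\ge2$ and the passage to higher rank matter; for the latter, see the next remark. We make no claim about the curvature criterion when $s=1$.
\end{rem}

\begin{rem}
In the Hardy and Bergman range $s\ge d$, the criterion does hold for $m=1$, as a direct consequence of \cite{CSW}. Indeed, let $T$ be a restriction of $S^*_{s,E}$ whose eigenspaces form a line bundle and span the space. By \eqref{curv}, a bounded potential exists exactly when $\mathcal N$ has a frame $f$ with $|f|\asymp1$. A similarity provides such a frame. Conversely, given $f$, the row operator $M_{f^\#}:\M_s\otimes E\to\M_s$ is bounded, and it is onto by \cite[Theorem 2]{CSW}. Its adjoint is bounded below and maps $k^s_{\bar\la}$ to $k^s_{\bar\la}\otimes f(\la)$, so it is the required similarity.
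\end{rem}

\begin{rem}
The positive half of Corollary \ref{corona} is the theorem of \cite{CSW}. The negative half includes the algebra $H^\infty(\B_d)$, whose corona problem is recorded as open in \cite{X}; it is incompatible with the affirmative answer announced in \cite{P}. Since the data are multipliers for every $s>1$, it also settles the whole intermediate range $1<s<d$.
\end{rem}

To prove Theorem \ref{transfer}, we first show how to modify a map near the boundary so that given lines in one of its fibers become connected (Section 3). We then copy the map along these lines (Section 4). Alternating the two operations gives Theorem \ref{transfer} (Section 5). Theorem \ref{main} and the corollaries follow in Sections 6 and 7.

\section{Modification of a map near the boundary}

Fix the domain $Y$. A holomorphic map $\Phi:\B\to Y$ is \emph{admissible} if its range is relatively compact in $Y$. It is \emph{regular} if, in addition, it is holomorphic near $\cB$. The components of a regular map are multipliers of $\M_1$.

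Throughout Sections 3 and 4 we are given $\e>0$, a compact set $C\subset\B$, and a finite set of exponents in $(1,2)$. Every inequality for $\|\cdot\|_\sigma$ in a statement is asserted for all $\sigma$ in this finite set. We say that $\Psi$ is \emph{close} to $\Phi$ if
$$
|\Psi-\Phi|<\e\ \text{ on }C,\qquad\|\Psi\|_\sigma\le\|\Phi\|_\sigma+\e .
$$

A \emph{horizontal arc} is a closed arc of a circle $u\mapsto\zeta\cos u+\zeta'\sin u$, where $\zeta,\zeta'$ is an orthonormal basis of $\C^2$. Such an arc meets the circle $\p L$ of any line in a finite set. A finite union $E$ of horizontal arcs is a peak-interpolation set for the ball algebra \cite[Chapter 10]{Ru}. In particular, the holomorphic polynomials are dense in $C(E)$.

\begin{lm}\label{steer}
Let $\Phi$ be regular, let $\cL$ be a finite family of lines, and let $E$ be a finite union of horizontal arcs. Let $H:E\times[0,1]\to Y$ be continuous, with $H(\zeta,t)=\Phi(\zeta)$ whenever $t=0$ or $\zeta$ lies on a line of $\cL$. Then there is an admissible map $\Psi$ close to $\Phi$ such that
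\begin{enumerate}
\item $\Psi$ is continuous on $\cB$, and its components are multipliers of $\M_1$;
\item $\Psi=\Phi$ on the lines of $\cL$;
\item $|\Psi-H(\cdot,1)|<\e$ on $E$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $\pi$ be the defining polynomial of $\cL$. The function $H-\Phi$ vanishes wherever $t\pi(\zeta)=0$. So there is a polynomial map $q$ for which
$$
\widetilde H(z,t):=\Phi(z)+t\,\pi(z)\,q(z,t)
$$
is as near to $H$ on $E\times[0,1]$ as we please. We may assume that $\widetilde H$ maps a neighborhood of $E\times[0,1]$ in $\cB\times\C$ into a compact subset of $Y$.

Put $h(z)=\int_E(1-\La z,\zeta\Ra)^{-1}|d\zeta|$. This function is continuous on $\cB\setminus E$ and has positive real part. Along a horizontal arc the integrand equals $(1-\cos u)^{-1}$, so Fatou's lemma gives $\re h(z)\to\infty$ as $z\to E$. Multiplication by $\La z,\zeta\Ra$ is a contraction on $\M_1$. Hence the kernel $(h(z)+\overline{h(w)})k^1_w(z)$ is positive, that is, $(h-1)/(h+1)$ is a contractive multiplier. For $0<\eta<1$ and $A>0$, let
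$$
t(z)=\frac{(h(z)/A)^\eta}{1+(h(z)/A)^\eta}.
$$
By von Neumann's inequality, $t$ is a contractive multiplier of $\M_1$. It is continuous on $\cB$ and equals $1$ on $E$. Its values lie within $O(\eta)$ of $[0,1]$. Since $|\tn\log h|\lesssim1$, we also have $|\tn t|\lesssim\eta$.

Let $\eta\to0$, and let $A\to\infty$ so fast that $t\to0$ uniformly on compact subsets of $\cB\setminus E$. Put $\Psi(z)=\widetilde H(z,t(z))$. These maps are eventually admissible, they satisfy (1)--(3), and they converge to $\Phi$ on $C$. Their multiplier norms on $\M_1$ are bounded, and $|\tn\Psi|\lesssim\ell^{1/2}+\eta$. So each local limit is either constant or the composition of $\Phi$ with an automorphism. Lemmas \ref{norms}(2) and \ref{loc} give the bound for $\|\Psi\|_\sigma$.
\end{proof}

\begin{lm}\label{attach}
Let $\Phi$ and $\Phi'$ be regular. There are a regular map $\Psi$ and an automorphism $\gamma$ such that $|\Psi-\Phi|<\e$ and $|\Psi\circ\gamma-\Phi'|<\e$ on $C$, and
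$$
\|\Psi\|_\sigma\le\max(\|\Phi\|_\sigma,\|\Phi'\|_\sigma)+\e.
$$
\end{lm}

\begin{proof}
Fix $\zeta\in\p\B$. Apply Lemma \ref{steer} to a short arc through $\zeta$ and a homotopy to the constant $\Phi'(-\zeta)$. This gives a map $\Phi_1$ close to $\Phi$, with $\Phi_1(\zeta)$ as near to $\Phi'(-\zeta)$ as we please.

Let $\gamma$ be a long hyperbolic translation from $-\zeta$ towards $\zeta$, and put
$$
\Psi=\Phi_1+\Phi'\circ\gamma^{-1}-\Phi'(-\zeta).
$$
Near $\zeta$, this map is uniformly near $\Phi'\circ\gamma^{-1}$. Away from $\zeta$, it tends uniformly to $\Phi_1$ as the translation length grows. So $\Psi$ is admissible and has the approximation properties. In any local limit, at least one of the first two summands is constant, and Lemma \ref{loc} gives the bound for $\|\Psi\|_\sigma$. Finally, replace $\Psi$ by $\Psi_r$ with $r$ near $1$.
\end{proof}

\begin{lm}\label{connect}
Let $\Phi$ be regular and constant on each line of a finite family $\cL$, whose members are pairwise disjoint in $\cB$. Let $x$ be one of these constant values, let $\cL_x$ consist of the lines on which it is taken, and put $\cL'=\cL\setminus\cL_x$. Then there are an admissible map $\Psi$ close to $\Phi$ and a finite union of lines $Z$ such that
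\begin{enumerate}
\item $Z$ contains the lines of $\cL_x$, and $Z\cap\B$ is connected;
\item $Z\cap\cB$ does not meet the lines of $\cL'$;
\item $\Psi=x$ on $Z\cap\B$, and $\Psi=\Phi$ on the lines of $\cL'$.
\end{enumerate}
\end{lm}

\begin{proof}
The complement in $\p\B$ of the circles $\p L$, $L\in\cL'$, is connected. By Chow's theorem, applied to the two horizontal invariant vector fields on $\p\B=SU(2)$, any two of its points are joined within it by a chain of horizontal arcs. So there is a connected finite union $E$ of horizontal arcs that meets every line of $\cL_x$ and no line of $\cL'$.

The set $E$ is a finite graph and $Y$ is simply connected. Hence $\Phi|_E$ is homotopic to the constant $x$, relative to the finite set where $E$ meets the lines of $\cL_x$. Lemma \ref{steer} gives a map $\Phi_1$ close to $\Phi$ and equal to $\Phi$ on all lines of $\cL$, with $|\Phi_1-x|<\e'$ on $E$. Here $\e'$ is as small as we please.

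For $a<1$ near $1$, choose $O((1-a)^{-1/2})$ points $\zeta_j\in E$ that divide $E$ into horizontal arcs of length at most $(1-a)^{1/2}$. Include among them a point of each line of $\cL_x$. Let $Z$ be the union of the lines of $\cL_x$ and the lines $\La z,\zeta_j\Ra=a$.

If $\zeta_j$ and $\zeta_k$ are the ends of one of the small arcs, of length $u$, the corresponding lines meet at a point of norm $a/\cos(u/2)<1$. If $\zeta_j\in\p L$, the line $\La z,\zeta_j\Ra=a$ meets $L$ at a point $z$ with $|z|^2=1-2(1-a)+O((1-a)^2)$. So (1) holds for $a$ near $1$. So does (2), because the new disks lie near $E$.

The product
$$
B_a(z)=\prod_j\frac{a-\La z,\zeta_j\Ra}{1-a\La z,\zeta_j\Ra}
$$
is a contractive multiplier of $\M_1$, and it vanishes on the new lines. Each factor is $1+O(1-a)$ away from $E$. So, as $a\to1$, we have $B_a\to1$ together with its derivatives, uniformly on compact subsets of $\cB\setminus E$.

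Let $\pi$ be the defining polynomial of $\cL_x$. Lemma \ref{ext} gives maps $u_a$ with $[u_a]\to0$ and $\pi u_a=(\Phi_1-x)(B_a^{-1}-1)$ on the lines of $\cL'$. Then
$$
\Psi=x+(\Phi_1-x+\pi u_a)B_a
$$
satisfies (3). Near $E$ it is within $2\e'$ of $x$, and away from $E$ it tends uniformly to $\Phi_1$. So it is admissible if $\e'$ is small and $a$ is near $1$.

Finally, $\|\pi u_aB_a\|_\sigma\to0$, and the maps $(\Phi_1-x)B_a$ are bounded in $\Mult(\M_1)$. A local limit of these maps is a constant, or $\Phi_1-x$ composed with an automorphism, or of the form $cB$ with $|c|\le\e'$ and $B$ a contractive multiplier of $\M_1$. Lemmas \ref{norms}(2) and \ref{loc} complete the proof.
\end{proof}

\section{Copying a map along a tree of lines}

\begin{prop}\label{copy}
Let $\Phi$ be regular, and let $x\in Y$ and $k\ge1$. Let $Z=L_1\cup\dots\cup L_r$ be a union of lines, no two of which meet on $\p\B$. Suppose that $Z\cap\B$ is connected and that $\Phi=x$ on it. Let $Z'$ be a finite union of lines that are disjoint in $\cB$ from each other and from $Z$.

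Then there are an admissible map $\Psi$ and a finite set $\Omega$ of automorphisms such that:
\begin{enumerate}
\item $\|\Psi\|_\sigma\le\|\Phi\|_\sigma+\e$;
\item for $\omega\in\Omega$, we have $|\Psi\circ\omega-\Phi|<\e$ on $C$ and $\Psi\circ\omega=\Phi$ on $Z'\cap\B$;
\item the sets $\omega(Z'\cap\cB)$, $\omega\in\Omega$, are pairwise disjoint;
\item for every holomorphic $g:\B\to\C^k$ with $|g|\le1$, there is $\omega\in\Omega$ such that $g\circ\omega$ has oscillation less than $\e$ on $Z\cap C$.
\end{enumerate}
\end{prop}

The construction has two small parameters: first $\eta$ is chosen, then $\delta$. Implied constants do not depend on $\delta$, and they depend on $\eta$ only where we write $\lesssim_\eta$. The symbol $o(1)$ refers to $\delta\to0$ with $\eta$ fixed.

\subsection{The group}
Choose $c>0$ so small that each compact set
$$
U_i=\{z\in\cB:\rho(z,\p L_i)\le c\}
$$
is disjoint from the other sets $U_j$, from the other lines $L_j$, from $Z'$, and from $0$.

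Conjugating a fixed cocompact lattice in $SU(1,1)$, we get for each $i$ a discrete group that acts cocompactly on $L_i\cap\B$. By residual finiteness, it has a subgroup $\Gamma_i$ of finite index such that $\ell_\gamma\le\delta$ for all $\gamma\in\Gamma_i\setminus\{1\}$. The convergence of Poincar\'e series in the disk gives
\begin{equation}\label{poin}
\sup_{a\in\B}\sum_{\gamma\in\Gamma_i}\ell(\gamma a)^t\lesssim1\qquad(t>1).
\end{equation}

Let $\gamma\in\Gamma_i\setminus\{1\}$. The points $\gamma^{\pm1}0$ lie at a fixed hyperbolic distance from $L_i$, so $\rho(\gamma^{\pm1}0,\p L_i)\lesssim\ell_\gamma$. By \eqref{mob},
\begin{equation}\label{ping}
\rho(\gamma z,\p L_i)\lesssim\ell_\gamma,\qquad\ell(\gamma z)\asymp\ell_\gamma\,\ell(z)\qquad(z\in\cB\setminus U_i).
\end{equation}
For small $\delta$, therefore, $\gamma$ maps $\cB\setminus U_i$ into $U_i$. So the groups $\Gamma_i$ generate their free product $K$. For a reduced word $\gamma=\gamma_1\cdots\gamma_p$ with $\gamma_j\in\Gamma_{i_j}\setminus\{1\}$, we have
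\begin{equation}\label{word}
C_1^{-p}\prod_j\ell_{\gamma_j}\le\ell_\gamma\le C_1^p\prod_j\ell_{\gamma_j}.
\end{equation}
Thus $\ell_\gamma\lesssim\delta$ for $\gamma\ne1$, and the points of the orbit $K0$ are far apart. From \eqref{poin} and \eqref{word},
\begin{equation}\label{small}
\sum_{\gamma\in K\setminus\{1\}}\ell_\gamma^t=o(1)\qquad(t>1).
\end{equation}
Also, the sets $\omega(Z'\cap\cB)$, $\omega\in K$, are pairwise disjoint. This will give (3).

Put $\mu(z)=\max_{\gamma\in K}\ell(\gamma z)$. Let $\cF_0=\{\ell=\mu\}$ be the Dirichlet domain, and let $\cF$ be its hyperbolic $1$-neighborhood. Then $\ell\asymp\mu$ on $\cF$. By \eqref{ping} and \eqref{mob}, $\cF_0$ contains $Z'\cap\B$ and any given compact subset of $\B$ when $\delta$ is small.

For $z\in\cF$ and $\gamma\in K$, formula \eqref{mob} gives $\rho(z,\gamma^{-1}0)\gtrsim\ell_\gamma^{1/2}$, and hence $\rho(\gamma z,\gamma0)\lesssim\ell_\gamma^{1/2}$. Together with \eqref{ping}, this shows that for $z\in\cF$ and a reduced word as above,
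\begin{equation}\label{along}
\gamma_j\cdots\gamma_pz\in U_{i_j},\qquad\rho(\gamma_j\cdots\gamma_pz,\p L_{i_j})\lesssim\ell_{\gamma_j}^{1/2}\qquad(1\le j\le p).
\end{equation}
Applying \eqref{ping} to all letters but the last, and \eqref{poin} to the last one, we also get
\begin{equation}\label{orbit}
\sup_{a\in\cF}\sum_{\gamma\in K}\ell(\gamma a)^t\lesssim1\qquad(t>1).
\end{equation}

For $\omega\in K$, put
$$
\beta_\omega(y):=\frac{\ell_\omega}{\rho(y,\omega0)}=\rho(\omega^{-1}y,\omega^{-1}0)\le2 .
$$

\begin{lm}\label{sums}
The following estimates hold.
\begin{enumerate}
\item For $\theta>0$, uniformly in $y\in\B$ and $\omega_0\in K$,
$$\sum_{\omega\ne\omega_0}\beta_\omega(y)^4\,\ell_{\omega^{-1}\omega_0}^{\,\theta}=o(1).$$
\item For $\gamma\in K$ and $y\in\gamma\cF$,
$$\sum_\omega\beta_\omega(y)^4\le O(1)+o(1)\log(1/\ell_\gamma).$$
\end{enumerate}
\end{lm}

\begin{proof}
Call $\{\omega:2^{-j-1}<\ell_\omega\le2^{-j}\}$ the $j$-th generation. Since the orbit is separated, a generation has $O(4^i)$ elements with $\beta_\omega(y)\ge2^{-i}$. So the sum of $\beta_\omega(y)^3$ over one generation is $O(1)$.

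By \eqref{mob},
$$
\ell_{\omega^{-1}\omega_0}=\frac{\ell_\omega\ell_{\omega_0}}{\rho(\omega0,\omega_00)^2}\lesssim\min\Big(\delta,\frac{\ell_\omega}{\ell_{\omega_0}},\frac{\ell_{\omega_0}}{\ell_\omega}\Big)\qquad(\omega\ne\omega_0).
$$
Summing over the generations proves (1).

For (2), note that $\beta_\omega(y)^2=\ell_\omega\,\ell(\omega^{-1}y)/\ell(y)$. Since $\ell(\omega^{-1}y)\lesssim\ell(\gamma^{-1}y)$, this gives $\beta_\omega(y)^2\lesssim\ell_\omega/\ell_\gamma$. So the generations after that of $\gamma$ contribute $O(1)$ in all.

There are $O(1+\log(1/\ell_\gamma))$ other generations. Fix $t>0$. The terms with $\beta_\omega(y)<t$ contribute $O(t)$ per generation. Suppose that $\omega\ne\omega'$ both have $\beta(y)\ge t$, with $\ell_{\omega'}\le\ell_\omega$. Then $\rho(\omega0,\omega'0)\lesssim\ell_\omega/t$, so
$$
t^2\ell_{\omega'}/\ell_\omega\lesssim\ell_{\omega^{-1}\omega'}\lesssim\delta.
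$$
Such elements are therefore at least $\log_2(t^2/\delta)-O(1)$ generations apart. Take $t=\delta^{1/4}$.
\end{proof}

\subsection{A product vanishing on the other copies}
Let $\pi_j$ be the defining polynomial of all the lines of $Z\cup Z'$ except $L_j$. It is bounded below on $U_j$. If the last letter of $\omega\ne1$ belongs to $\Gamma_j$, then $\omega^{-1}0\in U_j$, and we put
$$
q_\omega(y)=1-\Big(1-\frac{\pi_j(\omega^{-1}y)}{\pi_j(\omega^{-1}0)}\Big)^9,
\qquad
W=\prod_{\omega\ne1}q_\omega .
$$
Since $|\omega^{-1}y-\omega^{-1}0|\lesssim\beta_\omega(y)^{1/2}$, we have
\begin{equation}\label{q}
|1-q_\omega|\lesssim\beta_\omega^4,\qquad
|\tn q_\omega|\lesssim\beta_\omega^4\,\mu^{1/2},\qquad
|q_\omega(y)|\lesssim|\pi_j(\omega^{-1}y)|.
\end{equation}
So $W$ is holomorphic in $\B$, and it vanishes on $\omega(Z'\cap\B)$ for all $\omega\ne1$. On $\cF$ we have $\beta_\omega\lesssim\ell_\omega^{1/2}$. Hence \eqref{small} gives
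\begin{equation}\label{W}
|W-1|+\ell^{-1/2}|\tn W|=o(1)\qquad\text{uniformly on }\cF .
\end{equation}

\begin{lm}\label{decay}
Let $h$ be a function on $\B$ with $|h(y)|\lesssim\rho(y,\p L_i)^{1/2}$ for all $i$. If $\delta$ is small, then $|hW|\lesssim\ell_\gamma^{1/5}$ on $\gamma\cF$ for every $\gamma\ne1$.
\end{lm}

\begin{proof}
Let $y=\gamma z$, where $z\in\cF$ and $\gamma=\gamma_1\cdots\gamma_p$ is reduced. By \eqref{along}, $|h(y)|\lesssim\ell_{\gamma_1}^{1/4}$. For $2\le j\le p$, the polynomial $\pi_{i_{j-1}}$ vanishes on $L_{i_j}$. So \eqref{q} and \eqref{along} give
$$
|q_{\gamma_1\cdots\gamma_{j-1}}(y)|\lesssim|\pi_{i_{j-1}}(\gamma_j\cdots\gamma_pz)|\lesssim\ell_{\gamma_j}^{1/4}.
$$
By \eqref{q} and Lemma \ref{sums}(2), the product of the remaining factors is $\lesssim\ell_\gamma^{-o(1)}$. Using \eqref{word}, we get
$$
|h(y)W(y)|\lesssim C_2^p\,\ell_\gamma^{1/4-o(1)}.
$$
Since $\ell_\gamma\le(C_1\delta)^p$, we also have $C_2^p\le\ell_\gamma^{-o(1)}$.
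\end{proof}

\subsection{The series}
Let $f=\Phi-x$. For $\zeta\in\p\B$, put
$$
\kappa^\zeta(y)=\Big(\frac{1-\La y,\zeta\Ra}{1+\eta-\La y,\zeta\Ra}\Big)^5 .
$$
This is a contractive multiplier of $\M_1$, and $|1-\kappa^\zeta(y)|\lesssim\min(1,\eta/\rho(y,\zeta))$.

Put $\kappa_1=1$. For $\omega\ne1$, put $\kappa_\omega=\kappa^\zeta$ with $\zeta=\omega^{-1}0/|\omega^{-1}0|$. This point $\zeta$ is within $o(1)$ of $Z\cap\p\B$, where $f$ vanishes. Hence
\begin{equation}\label{kf}
\sup_\B|\kappa_\omega f-f|\le O(\eta^{1/2})+o(1).
\end{equation}
For $y=\omega^{-1}z$ we have $\rho(y,\zeta)\le2\beta_\omega(z)$, and so
\begin{equation}\label{kappa}
|\kappa_\omega(y)|+\ell(y)^{-1/2}|\tn\kappa_\omega(y)|\lesssim_\eta\beta_\omega(z)^4 .
\end{equation}

Let $\pi$ be the defining polynomial of $Z$. Near $Z'\cap\cB$, the function $\kappa_\omega-1$ and its derivatives are $O(\eta)$. By \eqref{W} and Lemma \ref{ext}, there are maps $u_\omega$ with $[u_\omega]\le O(\eta)+o(1)$ such that
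$$
f_\omega:=\kappa_\omega\,(f+\pi u_\omega)\qquad\text{satisfies}\qquad f_\omega W=f\ \text{ on }Z'\cap\B .
$$
Define
$$
\Psi=x+\sum_{\omega\in K}\Psi_\omega,\qquad\Psi_\omega=(f_\omega W)\circ\omega^{-1}.
$$

Let $z\in\omega_0\cF$ and $\gamma=\omega^{-1}\omega_0$, so that $\omega^{-1}z\in\gamma\cF$. Lemma \ref{decay}, applied to $h=f+\pi u_\omega$, and \eqref{kappa} give
\begin{equation}\label{term}
|\Psi_\omega(z)|\lesssim_\eta\beta_\omega(z)^4\,\ell_\gamma^{1/5}\qquad(\omega\ne\omega_0).
\end{equation}
By Lemma \ref{sums}(1) and \eqref{W}, the series converges locally uniformly, and
\begin{equation}\label{approx}
\Psi\circ\omega_0=x+f_{\omega_0}+o(1)\qquad\text{uniformly on }\cF\text{ and in }\omega_0\in K.
\end{equation}
By \eqref{kf}, the right side is within $O(\eta^{1/2})+o(1)$ of $\Phi$. The translates of $\cF$ cover $\B$, and $C\subset\cF$. So $\Psi$ is admissible, and the first part of (2) holds for all $\omega\in K$, once $\eta$ and then $\delta$ are small. On $\omega_0(Z'\cap\B)$, every term with $\omega\ne\omega_0$ vanishes. This gives the second part of (2).

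\subsection{The seminorm}
Fix $1<\sigma'<\sigma$ and $2-\sigma'<b<1$. Let $z\in\omega_0\cF_0$ and $\gamma=\omega^{-1}\omega_0$. Differentiate the product defining $\Psi_\omega$, and use \eqref{q}, \eqref{kappa} and Lemma \ref{sums}(2). This gives
$$
|\tn\Psi_\omega(z)|\lesssim_\eta\beta_\omega(z)^4\,\mu(z)^{1/2}\,\ell_\gamma^{-o(1)} .
$$
For $\gamma\ne1$, the estimate \eqref{term} holds on the hyperbolic unit ball around $z$. So Cauchy's estimate gives $|\tn\Psi_\omega(z)|\lesssim_\eta\beta_\omega(z)^4\ell_\gamma^{1/5}$. The geometric mean of the two bounds, with weights $b$ and $1-b$, yields
$$
|\tn\Psi_\omega(z)|\lesssim_\eta\beta_\omega(z)^4\,\mu(z)^{b/2}\,\ell_\gamma^{(1-b)/10}.
$$
By Lemma \ref{sums}(1),
\begin{equation}\label{grad}
|\tn\Psi|^2\lesssim_\eta\mu^b\qquad\text{on }\B .
\end{equation}

We claim that $\|\Psi\|_{\sigma'}\lesssim_\eta1$. By \eqref{grad}, it is enough to bound
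$$
\int_\B\mu(z)^b\Big(\frac{\ell(a)\ell(z)}{\rho(z,a)^2}\Big)^{\sigma'}d\tau(z)
$$
uniformly in $a$. Since $\mu$ is $K$-invariant, we may assume that $a\in\cF_0$.

Let $D_i$ be the function $D$ transported to the line $L_i$. It is $\Gamma_i$-invariant, and $\ell\lesssim D_i$. Hence $\mu\lesssim D_i$ on $\Gamma_i\cF_0$. By Lemma \ref{norms}(1), these sets contribute $O(1)$.

Every other translate of $\cF_0$ has the form $\omega\gamma\cF_0$, where $\gamma\in\Gamma_i\setminus\{1\}$ and $\omega\ne1$ ends with a letter from some $\Gamma_j$, $j\ne i$. For $z$ in this translate, \eqref{along} gives $y:=\omega^{-1}z\in U_i$ and $\omega^{-1}a\in U_j$. So $\rho(y,\omega^{-1}a)\asymp1$, and by \eqref{mob},
$$
\frac{\ell(a)\ell(z)}{\rho(z,a)^2}\asymp\ell(\omega^{-1}a)\,\ell(y),\qquad\mu(z)\lesssim D_i(y).
$$
These translates contribute at most a constant times
$$
\sum_\omega\ell(\omega^{-1}a)^{\sigma'}\sum_i\int_\B D_i^b\,\ell^{\sigma'}d\tau .
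$$
This is $O(1)$ by \eqref{orbit} and Lemma \ref{norms}(1), and the claim follows.

We can now apply Lemma \ref{loc} as $\delta\to0$. Consider a local limit of the maps $\Psi\circ\psi$. If $\mu(\psi0)\to0$, the limit is constant by \eqref{grad}. Otherwise, by \eqref{approx}, it is the composition of $x+\kappa(f+\pi u)$ with an automorphism. Here $[u]=O(\eta)$, and either $\kappa=1$ or $\kappa=\kappa^\zeta$ with $\zeta\in Z\cap\p\B$.

We have $\|\kappa\pi u\|_\sigma=O(\eta)$. As $\eta\to0$, the maps $(\kappa-1)f$ tend to $0$ uniformly and stay bounded in $\Mult(\M_1)$. So $\|(\kappa-1)f\|_\sigma\to0$ uniformly in $\zeta$, again by Lemma \ref{loc}. This proves (1).

\subsection{The maximum principle}
Now fix $\eta$ and $\delta$. Let $g$ be as in (4), and let $M$ be the supremum of $|g|$ on the set $K(Z\cap\B)$. Each $\Gamma_i$ acts cocompactly on $L_i\cap\B$. So there are $\omega_j\in K$ and points $p_j$ in a compact subset of $Z\cap\B$ with $|g(\omega_jp_j)|\to M$.

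Pass to a subsequence such that $p_j\to p$ and $g\circ\omega_j\to g_\infty$. Then $|g_\infty|\le M$ on $Z\cap\B$, and $|g_\infty(p)|=M$. By the maximum principle for the Euclidean norm, $g_\infty$ is constant on any disk $L_i\cap\B$ at one of whose points $|g_\infty|=M$. Since $Z\cap\B$ is connected, $g_\infty$ is constant on all of it.

Thus, for each $g$, there is $\omega\in K$ such that $g\circ\omega$ has oscillation less than $\e$ on $Z\cap C$. For fixed $\omega$, this is an open condition on $g$ in the topology of locally uniform convergence. The set of all $g$ is compact in this topology, so finitely many $\omega$ suffice. This proves (4) and Proposition \ref{copy}. \qed

\section{Proof of Theorem \ref{transfer}}

We first prove a finite version of the theorem. Let $\Delta$ be a finite disjoint union of closed disks, and let $\xi:\Delta\to Y$ be affine on each disk. Let $\Delta_0\subset\Delta$ be a finite set. We call $\xi(t)$ the \emph{label} of a point $t\in\Delta_0$.

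\begin{lm}\label{finite}
For each $\sigma>1$ there is a constant $A_\sigma$, depending only on $Y$ and $\sigma$, with the following property. Given $\Delta$, $\xi$, $\Delta_0$, $k$, $\e$ and a finite set of exponents, there are a regular map $\Phi$ and a finite family $\cI$ of holomorphic maps $\iota:\Delta\to\B$ such that:
\begin{enumerate}
\item $\|\Phi\|_\sigma\le A_\sigma$ for the given exponents;
\item $|\Phi\circ\iota-\xi|<\e$ on $\Delta$ for all $\iota\in\cI$;
\item for every holomorphic $g:\B\to\C^k$ with $|g|\le1$, there is $\iota\in\cI$ such that $|g(\iota(t))-g(\iota(t'))|<\e$ whenever $t,t'\in\Delta_0$ have the same label.
\end{enumerate}
\end{lm}

\begin{proof}
Place the disks of $\Delta$ in a row in the plane, and join consecutive ones by segments. Extend $\xi$ continuously to the resulting compact set, with values in $Y$. By Mergelyan's theorem and a small correction, there is a polynomial map $\xi_1$ that is uniformly near this extension and equals $\xi$ on $\Delta_0$. It maps some simply connected neighborhood of the compact set into a compact subset of $Y$. Let $\chi$ be a conformal map of $\D$ onto this neighborhood, and start with
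$$
\Phi(z)=\xi_1(\chi(z_1)),\qquad\cI=\{\iota\},\qquad\iota(t)=(\chi^{-1}(t),0).
$$
A bounded function of $z_1$ is a multiplier of $\M_1$, with multiplier norm equal to its supremum. So Lemma \ref{norms}(2) gives $\|\Phi\|_\sigma\le A_\sigma-1$ for a suitable $A_\sigma$.

We now treat the labels one at a time. We maintain (2), we maintain (3) for the labels already treated, and we maintain the following condition:
\begin{itemize}
\item[$(*)$] if $\iota\in\cI$ and the label of $t\in\Delta_0$ is untreated, then $\iota(t)$ lies on a chosen line on which $\Phi$ is equal to $\xi(t)$; the chosen lines are pairwise disjoint in $\cB$.
\end{itemize}
At the start, the lines $z_1=\chi^{-1}(t)$ serve for $(*)$. There are finitely many steps, and each will increase the seminorms and the errors in (2) and (3) by an arbitrarily small amount. We always take the compact set $C$ to contain the images of all $\iota\in\cI$.

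An admissible map can be made regular at any stage. Replace $\Phi$ by $\Phi_r$, each $\iota$ by $\iota/r$, and each line $L$ by $L/r$, with $r$ near $1$. This preserves (2) and $(*)$, and it does not increase the seminorms. By the Schwarz lemma, it changes the error in (3) arbitrarily little. It also preserves the connectedness in $\B$ of a given finite union of lines. For all but finitely many $r$, no two of these lines will meet on $\p\B$.

Let $x$ be the next label. Apply Lemma \ref{connect} to the family of chosen lines, and then dilate. We obtain a regular map that is equal to $x$ on a connected union of lines $Z$. This union contains all the points $\iota(t)$ with label $x$. Let $Z'$ be the union of the chosen lines with the other untreated labels. Apply Proposition \ref{copy}. Replace $\Phi$ by $\Psi$ and $\cI$ by $\{\omega\circ\iota:\omega\in\Omega,\ \iota\in\cI\}$, and take the lines of the sets $\omega(Z')$ as the new chosen lines. Properties (2) and $(*)$ follow from statements (2) and (3) of the proposition.

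To check (3), let $g$ be given. First choose $\omega\in\Omega$ such that $g\circ\omega$ is almost constant on $Z\cap C$. This takes care of the label $x$ for $\omega\circ\iota$, simultaneously for all $\iota$ in the old family. Then apply the old property (3) to $g\circ\omega$, and choose $\iota$ that takes care of the earlier labels. A final dilation completes the step.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
It suffices to treat $d=2$ and to construct $\Phi$ satisfying (2), with $\|\Phi\|_\sigma<\infty$ for all $\sigma>1$. Indeed, for larger $d$ we regard $\Phi$ as a function of $(z_1,z_2)$ and restrict $g$ to $\B$. Statement (1) then follows from Lemma \ref{norms}(3), since $|\tn(F\circ\Phi)|\lesssim|\tn\Phi|$.

For $j\ge1$, let $X_j=Y\cap(2^{-j}\mathbb Z[i])^n$; we discard the finitely many $j$ for which this set is empty. For each $x\in X_j$ and each coordinate vector $e_\nu$, take one disk
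$$
\Delta_{x,\nu}=\{|t|\le\tfrac12\dist(x,\p Y)\},\qquad\xi(t)=x+te_\nu .
$$
Let $\Delta_0$ consist of the points of these disks that lie in $2^{-j}\mathbb Z[i]$. Apply Lemma \ref{finite} with $k=j$, $\e=1/j$, and the exponents $\sigma_i=1+2^{-i}$, $i\le j$. Call the results $\Phi_j$ and $\cI_j$.

Using Lemma \ref{attach}, we attach the maps $\Phi_j$ one after another. This gives regular maps $\Psi_j$ and automorphisms $\gamma_j$ with
$$
\|\Psi_j\|_{\sigma_i}\le\max(\|\Psi_{j-1}\|_{\sigma_i},A_{\sigma_i})+2^{-j}\qquad(i\le j).
$$
We arrange that $|\Psi_j\circ\gamma_j-\Phi_j|<2^{-j}$ on the images of the maps in $\cI_j$. We also arrange that $|\Psi_j-\Psi_{j-1}|<2^{-j}$ on $\{|z|\le1-1/j\}$ and on the images of all $\gamma_i\circ\iota$ with $\iota\in\cI_i$, $i<j$.

Then $\Psi_j$ converges locally uniformly to a map $\Phi:\B\to\overline Y$. By Fatou's lemma, $\|\Phi\|_{\sigma_i}<\infty$ for every $i$, and hence $\|\Phi\|_\sigma<\infty$ for all $\sigma>1$. Moreover, $|\Phi\circ\gamma_j\circ\iota-\xi|\lesssim1/j$ for $\iota\in\cI_j$.

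Let $g:\B\to\C^k$ be holomorphic with $|g|\le1$. For $j\ge k$, apply statement (3) of Lemma \ref{finite} to $g\circ\gamma_j$, and let $\iota_j\in\cI_j$ be the map that it provides. Let $g^j_{x,\nu}$ be the restriction of $g\circ\gamma_j\circ\iota_j$ to $\Delta_{x,\nu}$, and put $g_j(x)=g^j_{x,1}(0)$ for $x\in X_j$. The functions $g^j_{x,\nu}$ are holomorphic and bounded by $1$, and
\begin{equation}\label{grid}
|g_j(x+te_\nu)-g^j_{x,\nu}(t)|<1/j\qquad(t\in\Delta_{x,\nu}\cap2^{-j}\mathbb Z[i]).
\end{equation}
Move along one coordinate at a time and use Cauchy's estimate. For nearby points $x,x'\in X_j$ in a compact subset of $Y$, this gives
$$
|g_j(x)-g_j(x')|\lesssim|x-x'|+1/j.
$$
So a subsequence of $(g_j)$ converges to a continuous function $\widehat g$ on $Y$, in the sense that $g_j(x_j)\to\widehat g(x)$ whenever $X_j\ni x_j\to x\in Y$. By \eqref{grid} and Montel's theorem, $\widehat g$ is holomorphic in each variable, and therefore holomorphic.

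Finally, let $z_j$ be the image under $\gamma_j\circ\iota_j$ of the center of $\Delta_{x_j,1}$. Then $(\Phi(z_j),g(z_j))\to(x,\widehat g(x))$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $S^4$ be the unit sphere of $\mathbb R^5\subset\C^5$, and let $Q=\{w\in\C^5:\sum w_i^2=1\}$. The quadric $Q$ is a Stein manifold, and it deformation retracts onto $S^4$. Since $m\ge2$, complex vector bundles of rank $m$ on $S^4$ are classified by $\pi_3(U(m))=\mathbb Z$. Let $V_k$ be the bundle corresponding to $k\ge0$, so that $V_0$ is trivial.

By the Oka--Grauert principle and Cartan's theorems (see \cite{F}), $V_k$ extends to a holomorphic bundle on $Q$ that is a direct summand of a trivial bundle. This extension is the range of a holomorphic idempotent matrix function $p_k$. We take $p_0=I_m$. Since $H^2(Q,\mathbb Z)=0$, the line bundle $\Lambda^m\ran p_k$ has a holomorphic frame $f_k$.

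The domain $Y=\{w\in\C^5:\dist(w,S^4)<1/10\}$ is simply connected. The map $r(w)=w/(\sum w_i^2)^{1/2}$ is holomorphic near $\overline Y$, takes values in $Q$, and is the identity on $S^4$. Let $\Phi$ be given by Theorem \ref{transfer}, and put
$$
P_k=p_k\circ r\circ\Phi,\qquad\varphi_k=\log|f_k\circ r\circ\Phi|^2 .
$$
The entries of $P_k$ are multipliers of $\M_s$ for all $s>1$. The function $\varphi_k$ is plurisubharmonic, and it is bounded because $r(\overline Y)$ is compact. So \eqref{curv} gives statement (1).

Suppose that the eigenvector bundles of $T_k$ and $T_l$ are boundedly isomorphic. The isomorphism has the form
$$
k^s_{\bar\la}\otimes e\mapsto k^s_{\bar\la}\otimes X(\la)e,
$$
where $X(\la):\ran P_k(\la)\to\ran P_l(\la)$ is holomorphic in $\la$, and $X$ and $X^{-1}$ are bounded. Then $G=XP_k$ and $G'=X^{-1}P_l$ are bounded holomorphic matrix functions with
$$
G'G=P_k,\qquad GG'=P_l.
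$$
Apply Theorem \ref{transfer}(2) to $g=(G,G')$. The two identities pass to the closure, so there are holomorphic matrix functions on $Y$ with
$$
\widehat G'\widehat G=p_k\circ r,\qquad\widehat G\widehat G'=p_l\circ r.
$$
On $S^4$, the function $\widehat G$ is then an isomorphism from $V_k$ to $V_l$. Hence $k=l$, which proves (2).

An invertible operator that intertwines two tuples restricts to a bounded holomorphic isomorphism of their eigenvector bundles, with a bounded inverse. So the last assertion follows from (2). \qed

\section{Proof of corollaries}

\begin{proof}[Proof of Corollary \ref{serre}]
Let $Y$ be a thin tubular neighborhood of the sphere $\{(a,\bar a):|a|=1\}$ in $\C^3\times\C^3$. Then $Y$ is simply connected, and $\sum a_ib_i\ne0$ for $(a,b)\in\overline Y$. Write the map given by Theorem \ref{transfer} as $\Phi=(f,h)$. The column $h/\sum f_ih_i$ is a right inverse of the row $f$, and its entries are multipliers for all $s>1$.

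Suppose that $f$ is the first row of a matrix $G$ that is invertible over $H^\infty(\B_d)$. Apply Theorem \ref{transfer}(2) to $g=(G,G^{-1})$. We get a continuous map $S^5\to GL_3(\C)$ whose first row at the point $a$ is $a$. By the Gram--Schmidt process, the fibration $SU(3)\to S^5$ then has a section. This is impossible, because $\pi_4(SU(2))=\mathbb Z/2$ and $\pi_4(SU(3))=0$.

The kernel of $M_f:\M_s\otimes\C^3\to\M_s$ is a submodule, and it has a complement similar to $\M_s$. Suppose that it is similar to $\M_s\otimes E$. Comparing the joint eigenspaces of the adjoints gives $\dim E=2$. Then $M_f$ is the first component of an invertible module map on $\M_s\otimes\C^3$. This map and its inverse are matrices of multipliers, which we have just excluded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corona}]
The shell $Y=\{w\in\C^2:1/2<|w|<1\}$ is simply connected. Let $\Phi=(f_1,f_2)$ be given by Theorem \ref{transfer}. Then $|f_1|+|f_2|\ge|\Phi|\ge1/2$.

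A bounded solution $(g_1,g_2)$ would give holomorphic functions on $Y$ with
$$
w_1\widehat g_1+w_2\widehat g_2=1.
$$
By the Hartogs theorem, these functions and this identity extend to the whole ball. This is absurd at $w=0$. For $s\le1$, the corona theorem is proved in \cite{CSW}.
\end{proof}

\end{document}
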